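# Stable one-point blow-up for three-dimensional irrotational free-surface flow, with or without surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a bounded irrotational ideal fluid with a connected real-analytic free surface can develop infinite velocity and infinite curvature in finite time at exactly one point. The surface tension coefficient may be any σ ≥ 0. The initial data are explicit: a round solid torus with a small hole, moving with the velocity of a line sink. The blow-up persists under small analytic axisymmetric perturbations. The hole pinches off according to the law that Eggers, Fontelos, Leppinen and Snoeijer predicted in 2007 for the pinch-off of bubbles.

## 1. Introduction

An irrotational ideal fluid occupying a bounded domain $\Omega(t)\subset\mathbb R^3$ has velocity $u=\nabla\phi$. Its boundary moves with the fluid, and

$$\nabla^2\phi=0\ \text{ in }\Omega(t),\qquad \phi_t+\tfrac12|\nabla\phi|^2+\sigma\mathcal H=0\ \text{ on }\partial\Omega(t).\tag{1.1}$$

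Here $\mathcal H$ is the sum of the principal curvatures, positive for a ball. Uniform gravity is removed by passing to a freely falling frame, so our results also hold with gravity. Smooth solutions exist locally and are unique [4]. For $\sigma=0$, the Rayleigh–Taylor condition needed for this follows from Hopf's lemma whenever $u$ is not constant.

### Previous results

Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano constructed splash singularities in two dimensions, without surface tension [2] and with it [1]. Coutand and Shkoller [3] treated three dimensions. In a splash the surface touches itself, but its parametrization and the velocity stay smooth. The question left open is whether the free surface can produce a local loss of regularity from smooth data in a well-posed problem; see Liu and Pego [5]. The strongest results in this direction are the following.

- Córdoba, Enciso and Grubic [6] prove blow-up for waves that already have a corner.
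- Carballeira, Castro-López, García-Juárez, Gómez-Serrano and Pasquariello [7] construct self-similar two-dimensional capillary waves that form a corner. These are locally smooth perturbations, in $H^1\times H^{1/2}$, of an infinite wedge. Their formal asymptotics attribute the singularity to the focusing of ever shorter waves arriving from infinity.
- An entire boundary component can collapse. This happens for Rayleigh's spherical cavity [8] and for the hollow vortices of Chen, Walsh and Wheeler [9]. Luo and Yang [10] construct, from terminal data and for every $\sigma\ge0$, a tubular cavity that collapses onto a circle.

The recent blow-up theorems for Euler without boundary (see [11] and its references) are driven by vorticity, which vanishes here.

Experiments show a different singularity: a neck of air pinches off at one point. Using formal slender-body theory and numerics, Eggers, Fontelos, Leppinen and Snoeijer [12] predicted that the neck radius has the local exponent $\frac12+\frac1{4\sqrt\tau}$, where $\tau=-\log(t_*-t)$. To my knowledge, neither this law nor the existence of such a pinch-off had been proved for (1.1). We prove both.

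### The theorem

Use coordinates $(z,r)$ in the meridian half-plane. Axisymmetric data consist of a closed curve $X_0(\vartheta)$ in $\{r>0\}$ and the boundary value $\Psi_0(\vartheta)$ of the potential. The model data are

$$X^\delta=\big((1-\delta)\sin\vartheta,\ 1-(1-\delta)\cos\vartheta\big),\qquad \Psi^\delta=-\log\big(1-(1-\delta)\cos\vartheta\big).$$

They describe a round solid torus whose hole has radius $\delta$, with velocity $u=-e_r/r$.

**Theorem 1.** *Let $\sigma\ge0$ and let $\delta>0$ be sufficiently small, depending on $\sigma$. Let $(X_0,\Psi_0)$ be real, $2\pi$-periodic data that are holomorphic in $|\operatorname{Im}\vartheta|<\sqrt\delta$ and sufficiently close there to $(X^\delta,\Psi^\delta)$ in the supremum norm. Then (1.1) has a smooth solution on a finite interval $[0,t_*)$, with $\partial\Omega(t)$ an embedded analytic torus. There is a point $x_*$ on the axis such that the following hold as $t\uparrow t_*$, with $\tau=-\log(t_*-t)$.*

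**(i) Blow-up law.** *The distance $\mathsf r(t)$ from the fluid to the axis satisfies*

$$-\frac{(t_*-t)\,\dot{\mathsf r}}{\mathsf r}=\frac12+\frac1{4\sqrt\tau}+O\Big(\frac1\tau\Big),\qquad \mathsf r=(t_*-t)^{1/2}\,e^{-\frac12\sqrt\tau+O(\log\tau)}.$$

*At the neck, both $|u|$ and $|\mathcal H|$ equal $(t_*-t)^{-1/2+o(1)}$.*

**(ii) Profile.** *Near the neck $z=z(t)$, the surface is a graph $r=\mathsf R(z,t)$. There is a length $\Delta(t)$ such that, uniformly for bounded $y$,*

$$\frac{\mathsf R(z(t)+y\Delta(t),t)^2}{\mathsf r(t)^2}=1+y^2+O(\tau^{-1/2}),\qquad \log\frac{\Delta}{\mathsf r}=\frac12\sqrt\tau+O(1).$$

**(iii) One singular point.** *The meridian curves converge in $C^1$ to an embedded closed curve that touches the axis only at $x_*$. Away from $x_*$, the surface and the boundary velocity converge in $C^\infty$, and all spatial derivatives of $u$ stay bounded.*

No reflection symmetry is assumed. Stability is proved only among analytic axisymmetric potential flows; non-axisymmetric perturbations are expected to alter the singularity [13]. The theorem does not address the two-dimensional problem.

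### Method

Let $\varepsilon$ be the ratio of the neck's radius to its length. We show that the squared radius is a linear function of time, up to relative errors $1/|\log\varepsilon|$, during the time in which the radius halves. This is done in a space of analytic functions, at the cost of a small part of the strip of analyticity. Rescaling to the new neck doubles the strip, so the step can be repeated. The first correction to the linear motion makes $\varepsilon$ decrease. This closes the induction and gives the blow-up law.

As in [1], we use the tangent-angle and arclength formulation of Hou, Lowengrub and Shelley [14]. It gives the leading capillary term constant coefficients. The slender-body picture comes from [12], the analytic iteration from Nishida [15], and the idea of iterating a rescaled evolution from the renormalization method [16].

## 2. The equations in normalized variables

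Let $X=(Z,R)$ be the meridian curve, oriented counterclockwise, and let $s$ be arclength. Put $\mathbf t=(\cos\theta,\sin\theta)=X_s$ and $\mathbf n=(-\sin\theta,\cos\theta)$. Then $\mathbf n$ points into the fluid, and $\mathcal H=\theta_s-\cos\theta/R$. Let $\mathcal Nf$ be $-\partial_{\mathbf n}$ of the harmonic extension of $f$ to $\Omega$.

Suppose the curve moves by $X_t=V\mathbf n+T\mathbf t$, so that $\theta_t=V_s+T\theta_s$. Let $\phi$ be any smooth family of axisymmetric harmonic functions, with boundary value $\Psi$ and boundary gradient $u=\tilde V\mathbf n+W\mathbf t$. Incompressibility gives
$$\mathbf n\cdot\partial_{\mathbf n}u=\tilde V\mathcal H-W_s-WR_s/R.$$
Also $\mathbf n\cdot\partial_su=\tilde V_s+W\theta_s$. Therefore

$$\begin{aligned}\Psi_t&=\phi_t+V\tilde V+TW,\\ \tilde V_t&=-\mathcal N\phi_t+V\tilde V\mathcal H-(VW)_s-VWR_s/R+T\tilde V_s.\end{aligned}\tag{2.1}$$

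System (1.1) says that $\tilde V=V$ and $\phi_t=-\frac12(V^2+W^2)-\sigma\mathcal H$ on the curve.

A *state* consists of an embedded analytic closed curve in $\{r>0\}$, an analytic boundary potential, and a marked point $s=0$. We require that $R$ has a nondegenerate local minimum and that $V<0$ at the marked point. Evaluating there, define

$$\mathsf r=R,\qquad \Delta=\sqrt{R/R_{ss}},\qquad \mathsf U=-2V,$$

and set

$$\varepsilon=\frac{\mathsf r}{\Delta},\qquad \Lambda=\log\frac1\varepsilon,\qquad L=\frac1\Delta,\qquad \beta=\frac{\sigma}{\Delta\mathsf U^2}.$$

To evolve a state, freeze these numbers. Let $\ell$ be the length of the evolving curve divided by its initial length. Measure lengths in units of $\ell\Delta$, and time increments in units of $\ell^{3/2}\mathsf r/\mathsf U$. We keep the letters $s,t,T,\mathcal H,\mathcal N$ for the rescaled objects. Then $s$ ranges over a fixed circle $\mathbb T=\mathbb R/P\mathbb Z$. Write the physical quantities as

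$$X=\ell Y,\quad R=\ell\mathsf r h,\quad h=e^\lambda,\quad (V,W)=\ell^{-1/2}\mathsf U(v,w),\quad \Psi=\ell^{1/2}\mathsf U\Delta\psi.$$

The rescaled curve is $LY$, and $\mathcal H=\theta_s-\cos\theta/(\varepsilon h)$. With $m=\ell_t/\ell$, arclength is preserved by the choice

$$m=-\frac\varepsilon P\int_{\mathbb T}v\theta_s\,ds,\qquad T=\int_0^s(\varepsilon v\theta_s+m)\,ds'.$$

The equations become

$$\begin{aligned}
Y_t&=(\varepsilon v\mathbf n+T\mathbf t)/L-mY,\\
\lambda_t&=v\cos\theta/h+T\lambda_s-m,\\
\theta_t&=\varepsilon v_s+T\theta_s,\\
v_t&=-v^2\cos\theta/h+\varepsilon\mathcal N\big(\tfrac12(v^2+w^2)+\beta\mathcal H\big)\\
&\qquad+\varepsilon\big(v^2\theta_s-(vw)_s-vw\lambda_s\big)+Tv_s+\tfrac m2v,\\
w_t&=\partial_s\big(\tfrac\varepsilon2(v^2-w^2)+Tw-\varepsilon\beta\mathcal H\big)-\tfrac m2w.
\end{aligned}\tag{2.2}$$

We will solve (2.2) with the five unknowns treated as independent, and then recover the constraints

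$$LY_s=\mathbf t,\qquad LY_2=\varepsilon h,\qquad w=\psi_s,\qquad v=-\mathcal N\psi.\tag{2.3}$$

The neck is best described by
$$A=h^2,\qquad Q=2hv.$$
At $t=0$, the normalization gives $A(0)=1$, $A_s(0)=0$, $A_{ss}(0)=2$ and $Q(0)=-1$.

## 3. The Dirichlet–Neumann operator

Put $\nu=e_r-Y$, $a=\nu\cdot\mathbf t$ and $b=\nu\cdot\mathbf n$. When $\nu$ is close to $\mathbf n$, the rescaled fluid section is star-shaped about $Le_r$. It is then parametrized by
$$(s,\xi)\mapsto Le_r-Le^{-\xi/L}\nu(s),\qquad \xi>0.$$
In these coordinates the Dirichlet form, divided by $2\pi$, is

$$B(\phi,\chi)=\int_{\mathbb T\times(0,\infty)}r\,\mathbb M\nabla\phi\cdot\nabla\chi,$$

where

$$r=e^{-\xi/L}\varepsilon h+L(1-e^{-\xi/L}),\qquad \mathbb M=\frac1b\begin{pmatrix}a^2+b^2&-a\\-a&1\end{pmatrix}.$$

In this section $\lambda,a,b$ are arbitrary *complex* periodic functions. Dot products and the pairing $\langle f,g\rangle=\int_{\mathbb T}fg$ are bilinear. Write $[f]_k=\sup_x\|f\|_{H^k(x,x+1)}$. Multiplication by $f$ has norm at most $C[f]_2$ on $H^k$ for $|k|\le2$.

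Let $c_1$ be a small absolute constant. We assume the following for the coefficients and for a weight $\varpi$:

$$\begin{gathered}
\varepsilon\le\tfrac1{10},\qquad \varepsilon L\ge1,\qquad 5L\le P\le7L,\\
|\operatorname{Im}\lambda|\le1,\qquad \tfrac1{10}\le|h|\le10L/\varepsilon,\qquad \|a\|_{C^1}+\|b-1\|_{C^1}\le c_1,\\
[\lambda_s]_1+[a]_2+[b]_2\le C_0,\qquad C_0^{-1}\le|\varpi^2/h|\le C_0,\qquad |\partial_s^j\varpi|\le C_0|\varpi|\ \ (j\le4).
\end{gathered}\tag{3.1}$$

Set
$$|f|_k=\|\varpi f\|_{H^k},\qquad \|\phi\|_E^2=\int|r||\nabla\phi|^2,\qquad \|J\|_*^2=\int|J|^2/|r|.$$
Let $E_0$ be the space of finite-energy functions that vanish at $\xi=0$.

Since $|\arg r|\le1$ and $\mathbb M$ is close to the identity, $\operatorname{Re}B(\phi,\bar\phi)\ge\frac14\|\phi\|_E^2$. By Lax–Milgram, each $f\in H^{1/2}$ has a unique finite-energy extension $\phi_f$ with $B(\phi_f,\chi)=0$ for all $\chi\in E_0$. Define

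$$\langle\mathcal Gf,\chi|_{\xi=0}\rangle=B(\phi_f,\chi),\qquad \mathcal N=(\varepsilon h)^{-1}\mathcal G.\tag{3.2}$$

For coefficients coming from a real curve, this is the operator of Section 2. In general, (3.2) is the meaning of $\mathcal N$ in (2.2).

**Lemma 2.** *With constants depending only on $C_0$,*

$$|\mathcal Nf|_{k-1}\le\frac C{\varepsilon\Lambda}|f|_k\qquad(\tfrac12\le k\le\tfrac52),\tag{3.3}$$

$$\|\varpi\mathcal Nf-|D|(\varpi f)\|_{H^1}\le C\varepsilon^{-3/2}|f|_{3/2},\tag{3.4}$$

$$\Big|\Big\langle\mathcal Gf-\frac f{\Lambda b},\,g\Big\rangle\Big|\le\frac C{\Lambda^2}\big(|f|_1+\|f\|_{L^1}\big)\big(|g|_1+\|g\|_{L^1}\big).\tag{3.5}$$

*Proof.* By approximation, we may take all functions smooth. We have $|r|\ge c(\varepsilon+\xi)$ for $\xi\le L$. For $\xi\le1$,
$$|r|\simeq\varepsilon|h|+\xi\le C|\varpi|^2(\varepsilon+\xi).$$
Put $\xi_1=1-\varepsilon$. Let $\zeta(\xi)=-\Lambda^{-1}\log(\varepsilon+\xi)$ for $\xi\le\xi_1$, and $\zeta=0$ otherwise. Then $\zeta(0)=1$, and

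$$\int(\varepsilon+\xi)\zeta'^2\,d\xi=\frac1\Lambda,\qquad \sup(\varepsilon+\xi)\zeta^2+\int(\varepsilon+\xi)\zeta|\zeta'|\,d\xi\le\frac C{\Lambda^2}.\tag{3.6}$$

*Proof of (3.3).* By (3.6), the extension $\mathcal Ef=\zeta\varpi^{-1}e^{-\xi|D|}(\varpi f)$ satisfies
$$\|\partial_s^j\mathcal Ef\|_E\le C\Lambda^{-1/2}|f|_{j+1/2},\qquad j=0,1,2.$$
We have $|\partial_s(r\mathbb M)|\le C|r|$ and $|\partial_s^2(r\mathbb M)|\le p(s)|r|$ with $[p]_0\le C$. Sobolev embedding on unit intervals in $s$ therefore gives

$$\|[\partial_s^j,r\mathbb M]\nabla\phi\|_*\le C\sum_{i<j}\|\partial_s^i\phi\|_E,\qquad j=1,2.\tag{3.7}$$

Differentiate the equation for $\phi_f$ in $s$, and apply coercivity to $\partial_s^j(\phi_f-\mathcal Ef)\in E_0$. Inductively,

$$\|\partial_s^j\phi_f\|_E+\|\partial_s^j(r\mathbb M\nabla\phi_f)\|_*\le C\Lambda^{-1/2}|f|_{j+1/2},\qquad j=0,1,2.\tag{3.8}$$

Test the differentiated form of (3.2) with $\mathcal Eg$. This gives
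$$\|\varpi^{-1}\mathcal Gf\|_{H^{j-1/2}}\le C\Lambda^{-1}|f|_{j+1/2}.$$
Since $[\varpi^2/h]_2\le C$, interpolation proves (3.3).

*Proof of (3.4).* Split $\varpi f=f_++f_-$ into nonnegative and negative frequencies. Extend $f_\pm$ holomorphically to $\{\pm\operatorname{Im}z>0\}$. On $0<\xi<1$, the maps
$$z_\pm=s+\xi(a\pm ib)$$
are small $C^1$ perturbations of $s\pm i\xi$. They are thus bi-Lipschitz, with $\pm\operatorname{Im}z_\pm\simeq\xi$. Take a cutoff $\chi_0(\xi)$ that equals $1$ near $0$ and is supported in $[0,1)$. Put

$$\Pi=\chi_0\varpi^{-1}\sum_\pm f_\pm(z_\pm),\qquad F=\operatorname{div}(r\mathbb M\nabla\Pi).$$

Since $\mathbb M(1,a\pm ib)=(b\mp ia,\pm i)$, we have $\mathbb M\nabla z_\pm\cdot\nabla z_\pm=O(\xi)$. Also $|r|+|\nabla r|\le C|\varpi|^2$ for $\xi\le1$. Hence

$$|F/\varpi|\le C\sum_\pm\big(|f_\pm|+|f_\pm'|+\xi|f_\pm''|+(|a_{ss}|+|b_{ss}|)\,\xi|f_\pm'|\big),$$

with $f_\pm$ evaluated at $z_\pm$. Change variables, and use Sobolev embedding in $s$ for the last term. The result is $\|F/\varpi\|_{L^2}\le C|f|_{1/2}$.

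The outward conormal derivative of $\Pi$ at $\xi=0$ is
$$G_0=\varepsilon h\Big(\varpi^{-1}|D|(\varpi f)-\frac ab\frac{\varpi_s}{\varpi}f\Big).$$
Consequently

$$B(\phi_f-\Pi,\chi)=\langle\mathcal Gf-G_0,\chi|_{\xi=0}\rangle+\int F\chi.\tag{3.9}$$

For $\chi\in E_0$, Poincaré's inequality in $\xi$ gives
$$\|\varpi\chi\|_{H^1(\xi<1)}\le C\varepsilon^{-1/2}\|\chi\|_E.$$
Apply coercivity and (3.7) to (3.9) and to its $s$-derivative, whose source term is $-\int F\chi_s$. We obtain
$$\|\phi_f-\Pi\|_E+\|\partial_s(\phi_f-\Pi)\|_E\le C\varepsilon^{-1/2}|f|_{1/2}.$$
Testing both identities with $\mathcal Eg$ now yields
$$\|\varpi^{-1}(\mathcal Gf-G_0)\|_{H^{1/2}}\le C\varepsilon^{-1/2}|f|_{1/2}.$$

Thus $\varpi\mathcal N\varpi^{-1}-|D|$ has norm at most $C\varepsilon^{-3/2}$ on $H^{1/2}$. By (3.3), the same bound holds from $H^{5/2}$ to $H^{3/2}$. Interpolation proves (3.4).

*Proof of (3.5).* We compare $\phi_f$ with $\zeta(\xi)f(s)$. For $\xi\le1$ we have $|r-\varepsilon-\xi|\le C(\varepsilon|h|+\xi^2)$, and so

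$$\int_0^1\frac{|r-\varepsilon-\xi|}{(\varepsilon+\xi)^2}\,d\xi+\int_0^1\frac{|r-\varepsilon-\xi|^2}{(\varepsilon+\xi)^2|r|}\,d\xi\le C|\varpi|^2.$$

Together with (3.6), this gives

$$B(\zeta f,\zeta g)=\Lambda^{-1}\langle f/b,g\rangle+O(\Lambda^{-2}|f|_1|g|_1),\tag{3.10}$$

$$r\mathbb M\nabla(\zeta f)=\frac{f}{\Lambda b}(a,-1)\mathbf 1_{\xi<\xi_1}+J,\qquad \|J\|_*\le\frac C\Lambda|f|_1.\tag{3.11}$$

We estimate the two components of the main term in (3.11). Let $\chi\in E_0$ and $p=p(s)$. Integration by parts gives

$$\Big|\int_{\xi<\xi_1}p\chi_s\Big|=\Big|\int_{\xi<\xi_1}\Big(\frac{2\xi}{\xi_1}p\chi_s+\xi\Big(1-\frac\xi{\xi_1}\Big)p_s\chi_\xi\Big)\Big|\le C\|p\|_{H^1}\|\chi\|_E.$$

Next, $\int_{\xi<\xi_1}p\chi_\xi=\langle p,\chi(\cdot,\xi_1)\rangle$. The unitary Fourier coefficients in $s$ satisfy

$$|\hat\chi(k,\xi_1)|^2\le Cl_k\int_0^L(\varepsilon+\xi)\big(|\hat\chi_\xi|^2+k^2|\hat\chi|^2\big)\,d\xi,$$

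where $l_0=\Lambda$ and $l_k=\log(2+1/|k|)$ for $k\ne0$. For $k=0$, this follows by integrating $\hat\chi_\xi$ from $\xi=0$. For $k\neq0$, put $\xi^k=\frac12\min(1,1/|k|)\le L$. Choose a point of $(\xi^k/2,\xi^k)$ where $|\hat\chi|^2$ is at most its average on that interval, and integrate $\hat\chi_\xi$ from there.

Since $|\hat p(k)|^2\le\|p\|_{L^1}^2/P$ and $\Lambda\le P$, we have
$$\sum_kl_k|\hat p(k)|^2\le C(\|p\|_{L^2}^2+\|p\|_{L^1}^2).$$
Taking $p=af/b$ and $p=f/b$ respectively, we conclude that

$$|B(\zeta f,\chi)|\le C\Lambda^{-1}(|f|_1+\|f\|_{L^1})\|\chi\|_E,\qquad \chi\in E_0.\tag{3.12}$$

Coercivity then gives $\|\phi_f-\zeta f\|_E\le C\Lambda^{-1}(|f|_1+\|f\|_{L^1})$. Finally,
$$\langle\mathcal Gf,g\rangle=B(\zeta f,\zeta g)+B(\zeta g,\phi_f-\zeta f).$$
Apply (3.10) to the first term and (3.12) to the second. ∎

**Holomorphic extension.** The Lax–Milgram solution depends holomorphically on the coefficients. By (3.3), the map $(\lambda,a,b,f)\mapsto\mathcal Nf$ is therefore holomorphic from $(H^2)^4$ to $H^1$ where (3.1) holds strictly. It also commutes with real translations. Suppose the four inputs are holomorphic in a strip and satisfy (3.1) on each horizontal line. Applying the map to their complex translates shows that $\mathcal Nf$ is holomorphic in the strip, and that Lemma 2 applies on each line.

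## 4. Halving the neck

Let $\mathcal S_\rho=\{|\operatorname{Im}s|<\rho\}/P\mathbb Z$ and $\mathcal S=\mathcal S_{0.1}$. The *core* is $\mathcal R=\{s\in\mathcal S:|\operatorname{Re}s|<S\}$. Put

$$A^\kappa(s)=1+s^2+\kappa s^4,\qquad N(f)=\sup_{|\eta|<0.1}\|(h^{1/4}f)(\cdot+i\eta)\|_{L^2(\mathbb T)}.$$

Absolute constants are chosen in this order: $c_0$ small, $S\ge10$ large, $K_1$ large, $K_2$ large, and $\varepsilon_*$ small. In Sections 4 and 5, $C$ is independent of $K_1$ and $K_2$. The symbols $O(\cdot)$ and $o(1)$ may depend on them, and refer to $\varepsilon\to0$.

**Definition.** A state is *admissible with parameter* $\kappa\in[0,\frac14]$ if $Y,\lambda,\theta,\psi,v,w$ are holomorphic in $\mathcal S$ and the following hold. (The angle $\theta$ increases by $2\pi$ over a period.)

**(H1)** On $\mathcal R$, $|Q_s|\le K_1/\Lambda$ and $|\partial_s^3(A-A^\kappa)|\le K_2/\Lambda$. The number $\mathsf e=\frac12Q_{ss}(0)+\frac1{4\Lambda}$ satisfies $|\mathsf e|\le\frac1{3\Lambda}$.

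**(H2)** On $\mathcal S$, $|\lambda_s|\le3$, $|\theta_s|\le c_0$ and $|\nu-\mathbf n|\le c_0-\varepsilon^{1/4}$. On $\mathcal S\setminus\mathcal R$, $|h|\ge S/2$.

**(H3)** $N(v)\le100$, $N(w)\le\Lambda^{-1/2}$ and $N(\lambda_s)+N(\theta_s)\le\Lambda$.

**(H4)** $\varepsilon\le\varepsilon_*$, $\varepsilon L\ge1$ and $\beta L^{3/4}\le\varepsilon^2$.

Fix an admissible state, and denote its functions by a subscript $0$. We record some consequences of the definition.

On the real line, $\nu$ winds once, with angular speed $b/(L|\nu|^2)$. Hence $P=2\pi L(1+O(c_0))$. On $\mathcal R$, conditions (H1), (H2) and the identity $\sin\theta_0=\varepsilon h_{0,s}$ give

$$A_0=A^\kappa+O(\Lambda^{-1}),\qquad Q_0=-1+O(\Lambda^{-1}),\qquad \cos\theta_0=1+O(\varepsilon^2).\tag{4.1}$$

For $|\eta|\le0.1$ we have $\operatorname{Re}A^\kappa(x+i\eta)\ge0.98(1+x^2)$. Thus $0.9\le|h_0|\le3L/\varepsilon$ on $\mathcal S$. Put $\omega=h_0^{1/4}$ and $\omega_*=\sup_{\mathcal S}|\omega|$. By (H4),

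$$\omega_*\le C(L/\varepsilon)^{1/4}\le CL^{1/2},\qquad \beta^{1/2}\omega_*+\beta\omega_*L^{1/2}/\varepsilon\le C\varepsilon^{3/4}.\tag{4.2}$$

### The approximate motion

For $0\le t\le\frac34$, define

$$g=\frac{2v_0\cos\theta_0}{h_0},\qquad \bar h=e^{\bar\lambda}=h_0(1+tg)^{1/2},\qquad \bar v=v_0(1+tg)^{-1/2}.\tag{4.3}$$

From now on, bars refer to this approximation and not to conjugation. It solves
$$\bar\lambda_t=\bar v\cos\theta_0/\bar h,\qquad \bar v_t=-\bar v^2\cos\theta_0/\bar h,$$
and it has $\bar A=A_0+tQ_0\cos\theta_0$ and $\bar Q=Q_0$.

On $\mathcal S_{0.095}\setminus\mathcal R$, Cauchy's estimates and (H2)–(H3) bound $|g|+|g_s|$ by a numerical constant times $1/S$. Fix $S$ so that this bound is at most $10^{-3}$.

On $\mathcal R$, $\bar A$ is $o(1)$-close in $C^1$ to $A^\kappa-t$. This polynomial has at most four zeros, all purely imaginary and of modulus at least $\frac12$. Combining the two regions, we obtain

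$$\tfrac15\le|1+tg|\le1.01,\qquad |\bar\lambda_s|\le5.1,\qquad |\operatorname{Im}\bar\lambda|\le0.51\qquad\text{on }\mathcal S_{0.095}.\tag{4.4}$$

By Cauchy's estimates, on each line $|\operatorname{Im}s|\le0.09$,

$$\|\omega\bar v\|_{H^3}+\|\omega(\bar\lambda-\lambda_0)\|_{H^3}+\|\omega w_0\|_{H^3}\le C,\qquad \|\omega\bar\lambda_s\|_{H^2}+\|\omega\theta_{0,s}\|_{H^2}\le C\Lambda.\tag{4.5}$$

### The exact motion

Our unknown is
$$U=(U_Y,U_\lambda,U_\theta,U_v,U_w)=\omega\,(Y-Y_0,\ \lambda-\bar\lambda,\ \theta-\theta_0,\ v-\bar v,\ w-w_0),$$
with the norm
$$\|U\|_\rho=\|e^{\rho|D|}U\|_{H^2}+\beta^{1/2}\|e^{\rho|D|}U_\theta\|_{H^{5/2}}.$$
This norm is equivalent, uniformly in $P$, to the supremum of the corresponding Sobolev norms over the horizontal lines of $\mathcal S_\rho$. Let $\|\cdot\|_\rho^-$ be the same norm with both Sobolev indices lowered by one.

**Proposition 3.** *System (2.2) has a real solution on $0\le t\le\frac34$ that satisfies (2.3). It defines a smooth solution of (1.1) with embedded analytic boundary. Moreover,*

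$$\|U\|_{0.08}\le C/\Lambda,\qquad |m|+|Y_t|+|\theta_t|+|\theta_{st}|\le\varepsilon^{1/2}\ \text{ on }\mathcal S_{0.07}.\tag{4.6}$$

*On the disc $|s|\le0.06$,*

$$A_t=Q+O(\Lambda^{-2}),\qquad Q=Q_0+\frac1{4\Lambda}\log\frac{A^\kappa}{A^\kappa-t}+O(\Lambda^{-2}).\tag{4.7}$$

*Proof.* **Step 1: the linear part.** Define
$$\mathcal LU=\varepsilon\big(0,\ 0,\ \partial_sU_v,\ (1+\beta|D|)\partial_sU_\theta,\ (1+\beta|D|)|D|U_\theta\big).$$
At frequency $k$, its flow conserves
$$(1+\beta|k|)|\hat U_\theta|^2+|\hat U_v|^2\qquad\text{and}\qquad \hat U_w+i\operatorname{sgn}(k)\hat U_v.$$
So $e^{t\mathcal L}$ is uniformly bounded in every norm $\|\cdot\|_\rho$.

Write (2.2) as $U_t=\mathcal LU+F^0(t,U)+F^1(t,U)$, where the only nonzero components of $F^0$ are

$$F^0_\lambda=\omega\Big(\frac{v\cos\theta}h-\frac{\bar v\cos\theta_0}{\bar h}\Big),\qquad F^0_v=-\omega\Big(\frac{v^2\cos\theta}h-\frac{\bar v^2\cos\theta_0}{\bar h}\Big).$$

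**Step 2: the nonlinear terms.** We claim that for $\rho\le0.09$ and complex $U$ with $\|U\|_\rho<2c_0$,

$$\|F^0\|_\rho\le C,\qquad \|F^1\|_\rho^-\le C/\Lambda.\tag{4.8}$$

Work on one horizontal line. If $c_0$ is small, (H2) and (4.4) imply (3.1) with $\varpi=\omega^2$. By (4.5),
$$\|\omega v\|_{H^2}+\|\omega w\|_{H^2}\le C,$$
which proves the bound on $F^0$. We also have

$$\|\omega\lambda_s\|_{H^1}+\|\omega\theta_s\|_{H^1}+\beta^{1/2}\|\omega\theta_s\|_{H^{3/2}}\le C\Lambda,\qquad \|\omega\|_{H^2}\le CL.$$

Cauchy–Schwarz in the definitions of $m$ and $T$ gives $L|m|+[T]_2\le C\varepsilon\Lambda$.

The first three components of $F^1$ are

$$\frac\omega L(\varepsilon v\mathbf n+T\mathbf t)-m\omega Y,\qquad T\omega\lambda_s-m\omega,\qquad \varepsilon\omega\bar v_s-\varepsilon\frac{\omega_s}\omega U_v+T\omega\theta_s.$$

They contribute at most $C\varepsilon\Lambda^2$ to $\|F^1\|_\rho^-$. The same holds for every term of $F^1_v$ and $F^1_w$ that contains neither $\mathcal N$ nor $\beta$. Indeed, each such term has at most one derivative and a factor $\varepsilon$, $T$, $T_s$ or $m$.

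The main term is controlled by (3.3):

$$\|\varepsilon\omega\mathcal N(v^2+w^2)\|_{H^1}\le\frac C\Lambda\|(\omega v)^2+(\omega w)^2\|_{H^2}\le\frac C\Lambda.$$

For the capillary terms, write $\omega\mathcal H=\partial_sU_\theta+\mathcal H_1$, where

$$\mathcal H_1=\omega\theta_{0,s}-\frac{\omega_s}\omega U_\theta-\frac{\omega\cos\theta}{\varepsilon h},\qquad \|\mathcal H_1\|_{H^2}\le CL^{1/2}/\varepsilon.\tag{4.9}$$

Apply (3.3) to $\mathcal H_1/\omega$, and (3.4) to $\partial_sU_\theta/\omega$. Calderón's commutator estimate $\|[|D|,f]\|_{L^2\to L^2}\le C\|f_s\|_\infty$, used for $f=\omega$ and $f=\omega_s$, gives $\|[|D|,\omega]\|_{H^1\to H^1}\le C\omega_*$. With (4.2), we obtain

$$\begin{aligned}\varepsilon\beta\|\omega\mathcal N\mathcal H-|D|\partial_sU_\theta\|_{H^1}&\le C\big(\beta\omega_*L^{1/2}/\varepsilon+\varepsilon^{-1/2}\beta^{1/2}\omega_*+\varepsilon\beta\omega_*\big)\\&\le C\varepsilon^{1/4}.\end{aligned}\tag{4.10}$$

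Likewise,
$$\varepsilon\beta\|\omega\mathcal H_s-\partial_s^2U_\theta\|_{H^1}\le C\beta L^{1/2}\le C\varepsilon.$$
The subtracted terms are exactly the capillary terms included in $\mathcal L$. This proves (4.8).

**Step 3: iteration.** The maps $F^0$ and $F^1$ are holomorphic in $U$, and $F^0(t,0)=0$. Put $F=F^0+F^1$. Cauchy's estimates turn (4.8) into

$$\|F(t,U)-F(t,U')\|_{\rho'}\le C\Big(1+\frac1{\Lambda(\rho-\rho')}\Big)\|U-U'\|_\rho\tag{4.11}$$

for $\rho'<\rho$ and $\|U\|_\rho,\|U'\|_\rho\le c_0$. They also give $\|F(t,0)\|_{0.085}\le C/\Lambda$.

Let $U^0=0$ and $U^{j+1}(t)=\int_0^te^{(t-t')\mathcal L}F(t',U^j(t'))\,dt'$. Define

$$d_j(t,\rho)=0.085-\frac{1-2^{-j}+t}{400}-\rho,\qquad M_j=\sup_{d_j>0}\,e^{-\gamma t}d_j\,\|(U^{j+1}-U^j)(t)\|_\rho,$$

where $\rho\ge0$ and $0\le t\le\frac34$. Then $M_0\le C/\Lambda$. Where $d_{j+1}>0$, we have $d_i\ge c2^{-i}$ for $i\le j$. There,

$$\|U^j\|_\rho+\|U^{j+1}\|_\rho\le Ce^\gamma\sum_{i\le j}2^iM_i.\tag{4.12}$$

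Suppose the right side is at most $c_0$. At time $t'$, apply (4.11) with the larger radius $\rho+\frac12d_{j+1}(t',\rho)$. This gives

$$\|(U^{j+2}-U^{j+1})(t)\|_\rho\le CM_j\int_0^t\Big(1+\frac1{\Lambda d_{j+1}(t',\rho)}\Big)\frac{e^{\gamma t'}\,dt'}{d_{j+1}(t',\rho)}.$$

Hence $M_{j+1}\le C(\gamma^{-1}+\Lambda^{-1})M_j$. Choose $\gamma$ large and then $\varepsilon_*$ small. By induction, $M_{j+1}\le M_j/4$, and the right side of (4.12) stays below $C/\Lambda<c_0$.

The iterates therefore converge to a real solution with $\|U\|_{0.08}\le C/\Lambda$. Differentiating the equation shows that it is smooth in $t$ on any smaller strip. The rest of (4.6) follows from (2.2) and Cauchy's estimates.

**Step 4: the constraints.** From (2.2),
$$(LY_s-\mathbf t)_t=-m(LY_s-\mathbf t),$$
so $LY_s=\mathbf t$. Next, $f=LY_2-\varepsilon h$ solves $f_t=Tf_s-mf$, so it vanishes. The real curve thus lies in $\{r>0\}$. It is star-shaped and embedded, because $b>0$ and $\nu$ winds once. In particular, $\mathcal N$ is its true Dirichlet–Neumann operator.

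Define $\psi$ from its initial value by
$$\psi_t=\tfrac\varepsilon2(v^2-w^2)+Tw-\varepsilon\beta\mathcal H-\tfrac m2\psi.$$
Then $\psi_s=w$. Apply (2.1) to the harmonic extension of $\psi$, and subtract the result from the equation for $v$. The defect $f=v+\mathcal N\psi$ satisfies

$$f_t=\varepsilon\mathcal N(vf)+\varepsilon v\mathcal Hf+Tf_s+\tfrac m2f,\qquad f|_{t=0}=0.$$

It is holomorphic in $\mathcal S_{0.07}$. By (3.3), the right side is a linear operator of norm at most $C'/(\rho-\rho')$ between the analytic $H^2$ spaces of radii $\rho>\rho'$. Here $C'$ may depend on the state.

Iterate the integral equation $j$ times, losing radius $0.01/j$ each time. This bounds $f$ by a constant times $(100C'jt)^j/j!$, which tends to zero for small $t$. By analytic continuation, $f$ vanishes on the whole strip for those times. Repeating the argument covers $[0,\frac34]$. So (2.3) holds, and (2.1) gives (1.1).

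**Step 5: the first correction.** In $Q_t=2h(v\lambda_t+v_t)$, the terms $v^2\cos\theta$ cancel. By Step 2, on $|s|\le0.06$,
$$A_t=Q+O(\varepsilon^{1/4}),\qquad Q_t=\mathcal G(v^2+w^2)+O(\varepsilon^{1/4}).$$

For $f=v^2+w^2$, we have $|f|_1+\|f\|_{L^1}\le C$ on each line. The function $\mathcal Gf-f/(\Lambda b)$ is holomorphic, so it equals its convolution with a radial mollifier of radius $0.01$. Applying (3.5) on each horizontal line of that convolution shows that it is $O(\Lambda^{-2})$ on the disc.

On the disc we also have
$$b=Y_1\sin\theta+(1-Y_2)\cos\theta=1+O(\varepsilon),\qquad w^2=O(\Lambda^{-1}),$$
$$v^2=\frac1{4(A^\kappa-t)}+O(\Lambda^{-1}).$$
Integration in time gives (4.7). ∎

By (4.1), (4.3), (4.6) and (H2), the function $A(\cdot,t)$ has a unique global minimum on the real circle. It is nondegenerate and lies at a point $s_*(t)=O(\Lambda^{-1})$.

## 5. Renormalization

Mark the point $s_*=s_*(\frac34)$ at time $\frac34$. This gives a new state, whose quantities carry a subscript $+$.

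**Proposition 4.** *The new state is admissible with parameter $\kappa/4$. Moreover,*

$$\Lambda_+=\Lambda+\frac{\log2}{4\Lambda}-\frac38\mathsf e+O(\Lambda^{-2}),\qquad \mathsf e_+=\frac{\mathsf e}4+O(\Lambda^{-2}),\tag{5.1}$$

$$\frac1{25\Lambda}\le\Lambda_+-\Lambda\le\frac1{3\Lambda}.\tag{5.2}$$

*Proof.* A superscript $\sharp$ denotes values at $t=\frac34$ in the old normalization. Put
$$\alpha_0=A^\sharp(s_*),\qquad \alpha_2=\tfrac12A^\sharp_{ss}(s_*),\qquad q=-Q^\sharp(s_*),\qquad \mu=\sqrt{\alpha_0/\alpha_2}.$$
Then $(\alpha_0,\alpha_2,q,\mu)=(\frac14,1,1,\frac12)+O(\Lambda^{-1})$. With $s=s_*+\mu y$,

$$A_+(y)=\frac{A^\sharp(s)}{\alpha_0},\qquad Q_+(y)=\frac{Q^\sharp(s)}q,\qquad (v_+,w_+)(y)=\frac{\sqrt{\alpha_0}}q(v^\sharp,w^\sharp)(s).$$

Also $\theta_+(y)=\theta^\sharp(s)$ and $Y_+(y)=\ell Y^\sharp(s)$, where $\ell=1+O(\varepsilon^{1/2})$. The parameters become

$$\mathsf r_+=\ell\sqrt{\alpha_0}\,\mathsf r,\quad \mathsf U_+=\frac{q\,\mathsf U}{\sqrt{\ell\alpha_0}},\quad L_+=\frac L{\ell\mu},\quad \varepsilon_+=\sqrt{\alpha_2}\,\varepsilon,\quad \beta_+=\frac{\alpha_0\beta}{\mu q^2}.\tag{5.3}$$

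The map $y\mapsto s$ sends the new strip into $\mathcal S_{0.06}$ and the new core into $0.6\mathcal R$. This restores the full width of analyticity.

*The recursions.* By (4.7) and Cauchy's estimates,
$$\tfrac12Q_{ss}(0,t)=\mathsf e-\frac1{4\Lambda(1-t)}+O(\Lambda^{-2}).$$
Both $Q_{sss}$ and $A_{sss}$ are $O(\Lambda^{-1})$ between $0$ and $s_*$. Hence

$$\alpha_2=1+\frac34\mathsf e-\frac{\log4}{4\Lambda}+O(\Lambda^{-2}),\qquad \frac12Q_+''(0)=\frac14\Big(\mathsf e-\frac1\Lambda\Big)+O(\Lambda^{-2}).$$

This proves (5.1). Since $|\mathsf e|\le1/(3\Lambda)$ and $\frac14\log2=0.173\ldots$, it also proves (5.2) and $|\mathsf e_+|\le1/(3\Lambda_+)$.

*(H4).* We have $\varepsilon_+<\varepsilon$ and $\varepsilon_+/\varepsilon=1+o(1)$. The quantity $\varepsilon L$ is multiplied by $2+o(1)$, and $\beta L^{3/4}$ is multiplied by $2^{-1/4}+o(1)$.

*(H1).* By (4.6), on the new core,
$$|Q_+'|\le0.6(K_1+C)/\Lambda.$$
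This is at most $K_1/\Lambda_+$ if $K_1$ is large.

Next, write
$$A^\sharp=A^\kappa-\tfrac34+(A_0-A^\kappa)+G.$$
By (H1), (4.3) and (4.6), $|G|\le CK_1/\Lambda$ on $\mathcal R\cap\mathcal S_{0.08}$. The function $A_0-A^\kappa$ and its first two derivatives vanish at $0$, so they are $O(\Lambda^{-2})$ at $s_*$. It follows that
$$|s_*|+|\alpha_0-\tfrac14|+|\alpha_2-1|\le CK_1/\Lambda.$$
We have $\mu^3/\alpha_0=\frac12+o(1)$ and $|\mu^4/\alpha_0-\frac14|\le CK_1/\Lambda$. Therefore, on the new core,
$$|\partial_y^3(A_+-A^{\kappa/4})|\le(0.6K_2+CK_1)/\Lambda.$$
This is at most $K_2/\Lambda_+$ if $K_2$ is large.

*(H2).* By (4.4) and (4.6),
$$|\lambda_+'|\le\mu(5.1+o(1))<3,\qquad |\theta_+'|\le\mu(c_0+\varepsilon^{1/2})<c_0.$$
The quantity $|\nu-\mathbf n|$ increases by at most $C\varepsilon^{1/2}$. By (5.2), its allowed bound increases by at least $\varepsilon^{1/4}/(200\Lambda)$, which is larger.

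If $y$ lies outside the new core, then either $s\notin\mathcal R$, or $s\in\mathcal R$ and $|\operatorname{Re}s|\ge0.49S$. In both cases $|h^\sharp(s)|\ge0.48S$. Thus $|h_+(y)|\ge S/2$.

*(H3).* Each $f\in\{v,w,\lambda_s,\theta_s\}$ transforms as $f_+(y)=(\frac12+o(1))f^\sharp(s)$. In the norm $N$, rescaling the weight contributes $2^{1/4}+o(1)$, and changing variables contributes $2^{1/2}+o(1)$. The product of the three factors is $2^{-1/4}+o(1)<0.85$. Since $|h^\sharp|\le1.01|h_0|$,

$$N_+(f_+)\le0.9\sup_{|\eta|\le0.06}\|(\omega f^\sharp)(\cdot+i\eta)\|_{L^2}.$$

By (4.5) and (4.6),
$$N_+(w_+)\le0.9(\Lambda^{-1/2}+C/\Lambda),\qquad N_+(\lambda_+')+N_+(\theta_+')\le0.9(\Lambda+C).$$
Both bounds suffice.

For $v$, we have $|\bar v|\le1.01|v_0|$ outside the core. Inside the core, $|\omega\bar v|\le3(1+x^2)^{-3/8}$ with $x=\operatorname{Re}s$. This function has $L^2(\mathbb R)$ norm less than $7$. Therefore
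$$N_+(v_+)\le0.9(101+7+o(1))<100.$$
This completes the proof. ∎

## 6. The initial data are admissible

Mark $\vartheta=0$ on the model torus. Direct calculation gives

$$\mathsf r=\delta,\qquad \Delta=\sqrt{\delta(1-\delta)},\qquad \mathsf U=2/\delta,\qquad \varepsilon=\sqrt{\delta/(1-\delta)},$$

$$\theta=\varepsilon s,\qquad \nu=(1-\delta)\mathbf n,\qquad h=1+\tfrac12p^2,\qquad (v,w)=-\frac{(\cos\varepsilon s,\ \sin\varepsilon s)}{2h},$$

where $p=\frac2\varepsilon\sin\frac{\varepsilon s}2$.

We have $\varepsilon L=1/(1-\delta)>1$ and $\beta L^{3/4}\le C\sigma\varepsilon^{9/4}$. So (H4) holds for small $\delta$.

On bounded sets, $A=A^{1/4}+O(\varepsilon^2)$, where $A^{1/4}$ is the polynomial $A^\kappa$ with $\kappa=\frac14$. Also $Q=-1+O(\varepsilon^2)$ there. So (H1) holds, with $\mathsf e=\frac1{4\Lambda}+O(\varepsilon^2)$.

Let $s=x+i\eta$ with $|x|\le\pi/\varepsilon$ and $|\eta|\le0.2$. Then $|\operatorname{Im}p|\le0.21$, $|\operatorname{Re}p|\ge2|x|/\pi$ and $|p'|\le1.01$. Hence

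$$0.97+0.2x^2\le|h|\le C(1+x^2),$$

$$|\lambda_s|=\Big|\frac{p'}{p+i\sqrt2}+\frac{p'}{p-i\sqrt2}\Big|\le\min\Big(2,\frac C{1+|x|}\Big).$$

These bounds give (H2). They also give
$$N(v)\le3,\qquad N(w)\le C\varepsilon\sqrt\Lambda,\qquad N(\lambda_s)\le C\sqrt\Lambda,\qquad N(\theta_s)\le C,$$
which imply (H3). All the inequalities hold strictly.

Now fix $\delta$, and let the data tend to the model data in the norm of Theorem 1. The marked point, the parameters and the period converge. The functions $Y,\lambda,\theta,\psi,w$ converge, with derivatives, locally uniformly on $|\operatorname{Im}s|\le0.2$.

The function $v=-\mathcal N\psi$ converges on the real line by standard elliptic theory. It is bounded on $|\operatorname{Im}s|\le0.15$ by Lemma 2. By Vitali's theorem, it converges locally uniformly on $|\operatorname{Im}s|\le0.1$. Thus all sufficiently close data are admissible with $\kappa=\frac14$.

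## 7. Proof of Theorem 1

Apply Propositions 3 and 4 repeatedly. We obtain admissible states at physical times $t_n$, with parameters $\kappa_n=4^{-n-1}$. The pieces join to form a smooth solution, since (1.1) determines all time derivatives from the state.

Step $n$ lasts $(\frac34+o(1))\mathsf r_n/\mathsf U_n$. By (5.3), successive durations have ratio close to $\frac14$. So $t_n\uparrow t_*<\infty$. From now on, $t$ is physical time, $t'\in[0,\frac34]$ is the rescaled time within a step, and constants may depend on the solution.

### 7.1. The blow-up law

By (5.2), $\Lambda_n\simeq\sqrt n$. Then (5.1) gives $\mathsf e_n=O(1/n)$ and
$$\Lambda_{n+1}^2-\Lambda_n^2=\tfrac12\log2+O(n^{-1/2}).$$
Put $x=\log\mathsf r(t)^{-2}$. By (5.3), $x_{n+1}-x_n=2\log2+O(n^{-1/2})$. Summing both relations, we get

$$\Lambda_n=\tfrac12\sqrt{x_n}+O(1).\tag{7.1}$$

Let $\mathsf f=-\frac d{dt}\mathsf r^2$, which is the value of $-2RV$ at the neck. During step $n$,
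$$\mathsf f=-\ell^{1/2}\mathsf r_n\mathsf U_n\,Q(s_*(t'),t')>0,\qquad x-x_n=-\log(1-t')+O(\Lambda_n^{-1}).$$
We may therefore regard $\mathsf f$ as a function of $x$. Since $Q_0(s_*(t'))=-1+O(\Lambda_n^{-2})$, formula (4.7) gives

$$\log\mathsf f(x)=\log\mathsf f(x_n)-\frac{x-x_n}{4\Lambda_n}+O(\Lambda_n^{-2}).\tag{7.2}$$

For $y\ge0$, sum (7.2) over the $O(1+y)$ steps between $x$ and $x+y$. By (5.2),

$$\log\frac{\mathsf f(x)}{\mathsf f(x+y)}=\frac y{4\Lambda_n}+O\Big(\frac{1+y^2}{\Lambda_n^2}\Big).$$

The left side is also $O((1+y)/\Lambda_n)$. We may therefore exponentiate and integrate against $e^{-y}$:

$$t_*-t=\int_0^\infty\frac{e^{-x-y}}{\mathsf f(x+y)}\,dy=\frac{\mathsf r^2}{\mathsf f}\Big(1+\frac1{4\Lambda_n}+O(\Lambda_n^{-2})\Big).\tag{7.3}$$

By (7.2), $\log\mathsf f=O(\sqrt n)$. Hence $\tau=x+O(\sqrt n)$, and (7.1) becomes $\Lambda_n=\frac12\sqrt\tau+O(1)$. Since $\mathsf f=-2\mathsf r\dot{\mathsf r}$, equation (7.3) is the first formula in (i). Integrating it in $\tau$ gives the second.

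At the neck, $|u|\sim|\dot{\mathsf r}|$ because $w\to0$, and $\mathcal H\sim-1/\mathsf r$ because $\varepsilon_n\to0$. This proves (i).

### 7.2. The profile

On $[-S,S]$, the $n$-th state satisfies
$$A=1+s^2+O(\Lambda_n^{-1}),\qquad Q=-1+O(\Lambda_n^{-1}).$$
Suppose these estimates hold on a fixed interval $[-S',S']$. There $\sin\theta=\varepsilon_nh\lambda_s=O(\varepsilon_n)$. By (4.3) and (4.6), throughout the step,
$$A=1-t'+s^2+O(\Lambda_n^{-1}),\qquad Q=-1+O(\Lambda_n^{-1}).$$
After rescaling, the next state satisfies the original estimates on $[-\frac32S',\frac32S']$. They therefore hold on every bounded interval, with constants depending on the interval.

On such an interval, the axial coordinate and arclength agree up to a relative error $O(\varepsilon_n^2)$. Taking $\Delta(t)=\mathsf r(t)/\varepsilon_n$ during step $n$ proves (ii).

### 7.3. The limiting curve

Label the points of the curve by normalized arclength, carrying the labels continuously through the steps. Since $\sum\varepsilon_n^{1/2}<\infty$, (4.6) shows that the position, the tangent angle and the length converge uniformly. The limit is a $C^1$ curve. It is star-shaped by (H2), and hence embedded.

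The closed real cores are nested intervals of labels, and they shrink to one label. At that label, $R\le C\mathsf r_n\to0$. Let $x_*$ be its limiting position.

Every other label eventually leaves the cores. After that, its normalized radius satisfies $h_{n+1}\ge1.9h_n$. By (4.5) and (4.6), its physical $\log R$ changes during step $n$ by at most
$$Ch_n^{-1/4}+\varepsilon_n^{1/2}.$$
This is summable, so the limiting radius at that label is positive.

### 7.4. Smoothness away from the singular point

Away from the neck, the remaining time is too short for the small scales to grow. We turn this observation into a bootstrap.

Put $d=(t_*-t)^{1/2}$. Write $F\preceq G$ if $F\le C_\iota d^{-\iota}G$ for every $\iota>0$. During step $n$, each of $\mathsf r_n$, $\Delta_n$ and $\mathsf U_n^{-1}$ equals $d^{1+o(1)}$. Time integration obeys $\int^td^{-p}\,dt\preceq1+d^{2-p}$.

The harmonic function $\phi_t$ has boundary value
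$$-\ell^{-1}\mathsf U_n^2\big(\tfrac12(v^2+w^2)+\beta\mathcal H\big).$$
By (4.2), (4.5), (4.6) and (4.9), the bracket is bounded in the norm $|\cdot|_1$ of Section 3. Thus (3.8) and scaling give

$$\|\nabla\phi_t\|_{L^2(\Omega(t))}\le C\mathsf U_n^2\Delta_n^{1/2}\preceq d^{-3/2}.\tag{7.4}$$

Fix a point of the limiting curve other than $x_*$. In rotated physical coordinates near this point, and for $t$ near $t_*$, the curve is a graph $x_2=\eta(x_1,t)$ with $|\eta'|\le1$. Let $\mathbf u(x_1,t)$ be the velocity on the graph. In this subsection, $\|\cdot\|_k$ is the Hölder norm $C^k$ on a small interval, which may shrink slightly each time an elliptic estimate is used.

Near this point, $\omega\simeq\mathsf r_n^{-1/4}$. The analytic bounds of Section 4 therefore give, for every $k\ge0$,

$$\|\mathbf u\|_k\preceq d^{-3/4-k},\qquad \|\eta'\|_k\preceq d^{-k}.\tag{7.5}$$

The equations are

$$\eta_t=\mathbf u_2-\mathbf u_1\eta',\qquad \mathbf u_t=(\nabla\phi_t+\eta_t\,\partial_2u)\big|_{x_2=\eta}.\tag{7.6}$$

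The divergence and curl equations express $\partial_2u$ on the graph as a linear combination of $\mathbf u'$ and $\mathbf u$. The coefficients are smooth functions of $(x_1,\eta,\eta')$.

By (7.5) and (7.6), $\|\eta_t'\|_k\preceq d^{-7/4-k}$. In particular, $\eta'$ is bounded in $C^{1/8}$. The following statement also holds with $\gamma=\frac14$:

$$\|\mathbf u\|_k\preceq1+d^{\gamma-1-k},\qquad \|\eta'\|_k\preceq1+d^{\gamma-k}\qquad\text{for all }k\ge0.\tag{7.7}$$

Assume (7.7) for some $\gamma\ge\frac14$. We show that it holds with $\gamma+\frac14$. The boundary value $f=-\frac12|\mathbf u|^2-\sigma\mathcal H$ of $\phi_t$ satisfies

$$\|f\|_{k+1}\le C\big(1+\|\mathbf u\|_0\|\mathbf u\|_{k+1}+\|\eta'\|_{k+2}\big)\preceq d^{-3/4}+d^{\gamma-11/4-k}.$$

We use the local boundary Schauder estimate in its standard tame form. For noninteger $k>0$ and small $\iota>0$,

$$\|\nabla\phi_t|_{x_2=\eta}\|_k\le C\Big(\|f\|_{k+1}+(1+\|\eta'\|_k)\big(\|f\|_{1+\iota}+\|\nabla\phi_t\|_{L^2}\big)\Big).$$

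Its constant is uniform in time, because $\eta'$ is bounded in $C^{1/8}$ and the graph stays away from the axis. The remaining term of (7.6) satisfies

$$\|\eta_t\,\partial_2u\|_k\le C\|\mathbf u\|_0\big(\|\mathbf u\|_{k+1}+\|\eta'\|_k\|\mathbf u\|_1\big).$$

Combining these estimates with (7.4) and (7.7), we obtain

$$\|\mathbf u_t\|_k\preceq d^{-3/2}+d^{\gamma-11/4-k}.\tag{7.8}$$

Integration in time gives the first half of (7.7) with $\gamma+\frac14$. Inserting this improved bound into the equation for $\eta$ gives

$$\|\eta_t\|_{k+1}\preceq d^{-3/4}+d^{\gamma-7/4-k}.\tag{7.9}$$

Integration now gives the second half. So (7.7) holds for all $\gamma$.

For fixed $k$, take $\gamma$ large. The right sides of (7.8) and (7.9) are then integrable up to $t_*$, so $\eta$ and $\mathbf u$ converge in $C^k$.

Finally, the Cartesian components of $u$ are harmonic, and they are bounded in $L^2$ by conservation of energy. Interior and boundary Schauder estimates therefore bound all their derivatives away from $x_*$. This proves (iii) and completes the proof of Theorem 1. ∎
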